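\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Twisted equations in the free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Problem}[Theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\begin{document}
\maketitle

\begin{abstract}
We answer Makanin's question on equations with automorphisms (Kourovka
Notebook, Problem 10.26(b)): in a free group of rank at least $3$, no
algorithm decides whether such an equation has a solution. We show that any
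two automorphisms generating $\Z^{2}$ modulo inner automorphisms suffice,
that any one automorphism of infinite outer order makes arithmetic
interpretable, and that the corresponding statements hold in torsion-free
hyperbolic groups.
\end{abstract}

\section{Introduction}
Write $F_{n}$ for the free group of rank $n$. A {\em twisted equation} over a
group $H$ is an equation
$$\theta_{1}(x_{1})^{\pm 1}\cdots\theta_{m}(x_{m})^{\pm 1}=1,$$
where each $x_{i}$ is an unknown or an element of $H$, and the $\theta_{i}$
are given automorphisms of $H$. When all the $\theta_{i}$ are the identity we
have an ordinary equation, and Makanin \cite{Makanin} proved:
\newline
{\em Theorem (A).} Solvability of ordinary equations in $F_{n}$ is decidable.

\vspace{2mm}
\noindent
In Problem 10.26 of the Kourovka Notebook \cite{Kourovka}, Makanin asked
about twisted equations. Part (a) is the twisted conjugacy problem, which was
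solved positively in \cite{BMMV}. Part (b) asks for an algorithm for
arbitrary twisted equations in a free group. Dahmani and Guirardel \cite{DG}
gave a partial answer:
\newline
{\em Theorem (B).} Solvability of systems of twisted equations in $F_{n}$ is
decidable, provided the automorphisms which occur generate a finite subgroup
of $\Out(F_{n})$.

\vspace{2mm}
\noindent
The later algorithms in \cite{DE} and \cite{DFNT} also assume a finite group
of symmetries.

We show that the answer to Makanin's question is negative. The starting point
is a family of words from Pillay's paper \cite{Pillay}. In proving that the
free group is not $CM$-trivial, Pillay repeats a single move many times and
obtains words which are essentially of the form
$$b\cdot ba\cdot ba^{2}\cdots ba^{m-1}.$$
These words have no long repeated subwords, so they form a non-negligible set
in the sense of Bestvina and Feighn. His argument turns on the consequence
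that a formula of group theory which holds of all of them must be generic.
Now the blocks of such a word form an orbit of the Nielsen automorphism
$b\mapsto ba$. Once this automorphism is in the language, the word satisfies
a short equation relating the two ends of the orbit, however far apart they
are. So Pillay's words can certify that an automorphism has been applied an
{\em unknown} number of times.

In section 2 we use them to define multiplication of integers by five
explicit twisted equations in $F_{3}$. This settles Makanin's problem in
every rank $n\geq 3$, with two fixed commuting Nielsen automorphisms (Theorem
\ref{makanin}). The argument is elementary.

In section 3 we show that nothing depends on the choice of automorphisms. Let
$H$ be a nonabelian free group of finite rank, or any noncyclic torsion-free
hyperbolic group. If $\phi,\psi\in\Aut(H)$ generate a copy of $\Z^{2}$ in
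$\Out(H)$, then systems of equations twisted by $\phi$ and $\psi$ are
undecidable (Theorem \ref{two}). If $\phi$ has infinite order in $\Out(H)$,
then $(H,\cdot,\phi)$ interprets the ring of integers (Theorem \ref{one}),
although $H$ itself is stable by Sela \cite{Sela}. Both results come from the
fact that, after composing $\phi$ with an inner automorphism, the map
$(k,x)\mapsto\phi^{k}(x)$ is definable by twisted equations. We do not
determine whether twisted equations are decidable in rank $2$, or for a
single automorphism. These cases are discussed in section 4.

The closest negative results concern other kinds of constraints. B\"uchi and
Senger \cite{BS} proved undecidability for word equations with letter counts,
and Durnev \cite{Durnev} for equations with endomorphisms in free semigroups.
Ciobanu and Garreta \cite{CG} treated constraints in the abelianization, for
free and hyperbolic groups of first Betti number at least $2$. Ciobanu, Gray
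and Levine \cite{CGL} did so for certain free-by-cyclic groups; see also
\cite{GL} for related groups, and \cite{Carvalho} for the Post correspondence
problem. We borrow from \cite{BS} and \cite{CG} the idea of multiplying $k$
by $q$ by taking the $q$th power of an element lying over $(k,1)\in\Z^{2}$.
The difficulty in Makanin's problem is that the language has no noninjective
homomorphism to count with. Nor may an unknown range over automorphisms, as
it does in a semidirect product.

We end the introduction with terminology and background. A subset of $H^{r}$
is {\em Diophantine} in $(H,\phi_{1},\ldots,\phi_{m})$ if it is defined by a
positive existential formula with parameters, in the language of groups with
function symbols for the $\phi_{i}$. Equivalently, it is a finite union of
projections of solution sets of finite systems of twisted equations. An
algorithm for such systems would decide all positive existential sentences.

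\begin{Fact}[\cite{Mat}]\label{dprm}
Every recursively enumerable subset of $\Z^{r}$ is a projection of the set of
integer zeros of an integer polynomial. In particular, solvability of
polynomial equations in $\Z$ is undecidable.
\end{Fact}

The remaining facts are used only in section 3. Let $(S,d)$ be a geodesic
space which is $\delta$-hyperbolic, in the sense that Gromov products satisfy
$(x|z)_{o}\geq\min\{(x|y)_{o},(y|z)_{o}\}-\delta$. For an isometry $g$ put
$\ell(g)=\lim_{i}d(o,g^{i}o)/i$. This is a conjugacy invariant, and
$\ell(g)\leq d(p,gp)$ for all $p$. If $\ell(g)>0$ then $g$ is {\em
loxodromic}, and has two fixed points at infinity, its {\em endpoints}.

\begin{Fact}\label{hyp}
There is $\kappa>0$, depending only on $\delta$, with the following
properties.
\newline
(i) If $(x_{i-1}|x_{i+1})_{x_{i}}\leq B$ and $d(x_{i},x_{i+1})>2B+\kappa$ for
all $i$, then
$d(x_{0},x_{m})\geq\sum_{i<m}(d(x_{i},x_{i+1})-2B-\kappa)$.
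\newline
(ii) Every loxodromic $g$ has an {\em axis}, namely a map $\alpha:\R\to S$
such that:
\begin{itemize}
\item $\alpha$ changes distances by at most $\kappa$, and $\alpha([x,y])$ is
at Hausdorff distance at most $\kappa$ from any geodesic joining $\alpha(x)$
to $\alpha(y)$;
\item $d(g^{i}\alpha(x),\alpha(x+i\ell(g)))\leq\kappa$ for all $i\in\Z$ and
$x\in\R$;
\item if $i\ell(g)\geq\kappa$ then
$d(p,g^{i}p)\geq i\ell(g)+2d(p,\alpha)-\kappa$ for all $p\in S$.
\end{itemize}
(iii) For any isometries $g,h$ there is a point which each of them moves by
at most $\kappa(1+\ell(g)+\ell(h)+\ell(gh))$.
\end{Fact}

\noindent
Parts (i) and (ii) are standard; see \cite{CDP} and \cite[Section
2]{Coulon}. Part (iii) is a weak form of the Bochi-type inequality of
Breuillard and Fujiwara \cite{BrF}, which extends Serre's lemma on trees.

An isometric action of $G$ on $S$ is {\em acylindrical} if for each $c$ there
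are $R$ and $m$ such that, whenever $d(p,q)\geq R$, at most $m$ elements of
$G$ move both $p$ and $q$ by at most $c$. A subgroup is {\em non-elementary}
if it contains infinitely many loxodromics, no two of which share an
endpoint. For loxodromic $g\in G$, let $E(g)$ be the stabilizer in $G$ of the
pair of endpoints of $g$. It contains the centralizer of $g$.

\begin{Fact}\label{acyl}
Let $G$ act acylindrically on $S$.
\newline
(i) There is $\epsilon>0$ such that $\ell(g)\geq\epsilon$ for all loxodromic
$g\in G$ \cite{Bowditch}.
\newline
(ii) Each $E(g)$ is virtually cyclic \cite[Lemma 6.5]{DGO}. So it is infinite
cyclic if $G$ is torsion-free.
\newline
(iii) A subgroup which contains a loxodromic and is not virtually cyclic is
non-elementary. An infinite normal subgroup of a non-elementary subgroup is
non-elementary \cite[Theorem 1.1 and Section 7]{Osin}.
\newline
(iv) If $G$ is torsion-free and non-elementary, and $1\neq t\in G$, then
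there is $g\in G$ such that $t,g$ freely generate a free group \cite{AD}.
\end{Fact}

\begin{Fact}[Genevois and Horbez \cite{GH}]\label{gh}
If $H$ is a hyperbolic group which is not virtually cyclic, then $\Aut(H)$
has a non-elementary acylindrical action on a geodesic hyperbolic space.
\end{Fact}

\section{Orbit products and multiplication in the free group}
In this section $F$ is the free group on $a,b,c$. Let $\sigma$ send $b$ to
$ba$ and fix $a,c$. Let $\tau$ send $c$ to $ca$ and fix $a,b$. These two
automorphisms commute. We represent the integer $k$ by $a^{k}$.

\begin{Definition} Let $\theta$ be an automorphism of a group $H$, let
$g\in H$ and let $m\in\Z$. The {\em orbit product} $P_{m}(g,\theta)\in H$ is
defined by $(g\theta)^{m}=P_{m}(g,\theta)\,\theta^{m}$ in
$H\rtimes\langle\theta\rangle$. So for $m\geq 0$ it is
$g\,\theta(g)\cdots\theta^{m-1}(g)$.
\end{Definition}

As $g\theta$ commutes with its $m$th power, $P=P_{m}(g,\theta)$ satisfies
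\begin{equation}\label{tel}
g\,\theta(P)=P\,\theta^{m}(g).
\end{equation}

\begin{Remark} The words $P_{m}(b,\sigma)=b\cdot ba\cdots ba^{m-1}$ all lie
in a Diophantine subset of $(F,\sigma)$ which is not generic, that is,
finitely many translates of it never cover $F$.
\end{Remark}
{\em Proof.} By (\ref{tel}) they satisfy
$\exists y\,(ya=ay\wedge b\,\sigma(X)=Xby)$. On killing $a$, we see that the
image of any solution $X$ commutes with $b$. So the solutions lie in a
subgroup of infinite index. \qed

\vspace{5mm}
\noindent
This is just the behaviour which is ruled out in \cite{Pillay} for the pure
group. To exploit it we use orbit products twice. One application of
(\ref{tel}), with $\theta=\sigma^{k}\tau$, multiplies $k$ by $q$. A second
application, with $\theta=\sigma$, eliminates the variable automorphism
$\sigma^{k}$.

Let $U=\{b,\ c,\ cb,\ b^{2}c^{2}\}$. For $u\in U$ let $u[x]$ be the result of
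replacing each $b$ in $u$ by $bx$, so that $u[a^{k}]=\sigma^{k}(u)$. Let
$M(x,y,z)$ be the following system of five equations in the unknowns $X$, $Y$
and $Z_{u}$ ($u\in U$):
\begin{align}
bc\;\tau(Y)&=X\,bz\,cy, \label{E}\\
X\,u\;\sigma(Z_{u})&=Z_{u}\,Y\,u[x]\qquad(u\in U).\label{Eu}
\end{align}

\begin{Proposition}\label{mult}
For $k,q,p\in\Z$, the system $M(a^{k},a^{q},a^{p})$ has a solution in $F$ if
and only if $p=kq$.
\end{Proposition}
{\em Proof.} Suppose $p=kq$. Put $\theta=\sigma^{k}\tau$ and
$$X=P_{q}(bc,\theta),\qquad Y=\sigma^{k}(X),\qquad Z_{u}=P_{k}(Xu,\sigma).$$
We have $\tau(Y)=\theta(X)$, $\theta^{q}(bc)=ba^{kq}ca^{q}$ and
$\sigma^{k}(Xu)=Yu[a^{k}]$. So all five equations are instances of
(\ref{tel}).

Conversely, fix a solution. Let $w\mapsto\bar w$ be the retraction
$F\to\langle b,c\rangle$ which kills $a$. Then
$\overline{\sigma(w)}=\overline{\tau(w)}=\bar w$ for all $w$.

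\vspace{2mm}
\noindent
{\em Claim.} $\bar X=\bar Y=(bc)^{m}$ for some $m\in\Z$.
\newline
{\em Proof.} Use Sanov's embedding of $\langle b,c\rangle$ in $SL_{2}(\Z)$,
under which
$$b=\begin{pmatrix}1&2\\0&1\end{pmatrix},\quad
c=\begin{pmatrix}1&0\\2&1\end{pmatrix},\quad
cb=\begin{pmatrix}1&2\\2&5\end{pmatrix},\quad
b^{2}c^{2}=\begin{pmatrix}17&4\\4&1\end{pmatrix}.$$
These four matrices span $M_{2}(\Q)$, because $cb-b-c=\mathrm{diag}(-1,3)$
and $b^{2}c^{2}-2b-2c=\mathrm{diag}(13,-3)$ span the diagonal matrices. By
(\ref{Eu}), $\bar Xu$ is conjugate to $\bar Yu$, so
$\mathrm{tr}((\bar X-\bar Y)u)=0$ for each $u\in U$. Hence $\bar X=\bar Y$.
By (\ref{E}) this element commutes with $bc$, so is a power of $bc$. This
proves the Claim.

\vspace{2mm}
\noindent
We now keep track of the letter $a$. Let $\chi:F\to\Z$ be the homomorphism
sending $a,b,c$ to $0,1,-1$. By a {\em cocycle} we mean a map
$f:F\to\Z[\lambda,\lambda^{-1}]$ such that
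$$f(vw)=f(v)+\lambda^{\chi(v)}f(w).$$
A cocycle is determined by its values on $a,b,c$, which can be chosen freely.
Its restriction to $K=\ker\chi$ is a homomorphism.

Let $D$ be the cocycle with $D(a)=1$ and $D(b)=D(c)=0$ (a Fox derivative). As
$\sigma$ and $\tau$ preserve $\chi$, the maps
$$\beta(w)=D(\sigma(w))-D(w),\qquad\gamma(w)=D(\tau(w))-D(w)$$
are cocycles. Their values on $a,b,c$ are $0,\lambda,0$ and
$0,0,\lambda^{-1}$ respectively. In particular $\beta(w)$ and $\gamma(w)$
depend only on $\bar w$, and therefore $D(\sigma^{k}(w))=D(w)+k\beta(w)$. We
compute
$$\beta(bc)=\lambda,\qquad\gamma(bc)=1,\qquad\beta(cb)=1,\qquad
\beta(b^{2}c^{2})=\lambda+\lambda^{2}.$$

By the Claim, $X,Y\in K$. Let $u$ be $cb$ or $b^{2}c^{2}$, and put
$w=(bc)^{m}u\in K$. Then $\beta(w)=m\lambda+\beta(u)\neq 0$, so $w\neq 1$. By
(\ref{Eu}), $\bar Z_{u}$ commutes with $w$, so $\bar Z_{u}^{\,i}=w^{j}$ for
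some $i\neq 0$ and some $j$. It follows that $Z_{u}\in K$ and
$\beta(Z_{u})=r_{u}\beta(w)$, where $r_{u}=j/i$. Every factor in (\ref{Eu})
now lies in $K$. Applying $D$ gives
$D(X)+\beta(Z_{u})=D(Y)+k\beta(u)$, that is,
$$D(Y)-D(X)=r_{u}m\lambda+(r_{u}-k)\beta(u).$$
The case $u=b^{2}c^{2}$ shows that $D(Y)-D(X)$ has constant term $0$. The
case $u=cb$ then shows that $r_{cb}=k$, and so
$$D(Y)-D(X)=km\lambda.$$
Finally apply $D$ to (\ref{E}). As $\gamma(Y)=m$, we get
$D(Y)+m=D(X)+p\lambda+q$. Hence $km\lambda+m=p\lambda+q$, which gives $q=m$
and $p=kq$. \qed

\vspace{5mm}
\noindent
Makanin's question is about a single equation. The passage from systems to
single equations is well known, and is usually attributed to Mal'cev.

\begin{Lemma}\label{malcev}
Let $a,b$ be distinct members of a basis of a free group. Then
$x^{2}ax^{2}a^{-1}=(ybyb^{-1})^{2}$ if and only if $x=y=1$.
\end{Lemma}
{\em Proof.} By Lyndon \cite{Lyndon}, elements of a free group with
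$A^{2}B^{2}=C^{2}$ commute pairwise. So in any solution $x$ commutes with
$axa^{-1}$, which forces $x=a^{k}$ for some $k$. Square roots being unique,
$(yb)^{2}(b^{-1})^{2}=ybyb^{-1}=(a^{k})^{2}$. By Lyndon's theorem again, $b$
commutes with $a^{k}$, so $k=0$. Then $(yb)^{2}=b^{2}$ and $y=1$. The
converse is clear. \qed

\begin{Theorem}\label{makanin}
Let $n\geq 3$. Extend $a,b,c$ to a basis of $F_{n}$, and let $\sigma,\tau$
fix the new basis elements. For every recursively enumerable $A\subseteq\Z$
there is a single equation $W(x,X_{1},\ldots,X_{l})=1$, twisted by $\sigma$
and $\tau$, such that
$$k\in A\iff W(a^{k},X_{1},\ldots,X_{l})=1\mbox{ has a solution in }F_{n}.$$
In particular, no algorithm decides whether a twisted equation has a solution
in $F_{n}$.
\end{Theorem}
{\em Proof.} The retraction $F_{n}\to F$ which kills the new basis elements
commutes with $\sigma$ and $\tau$. So Proposition \ref{mult} holds in
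$F_{n}$. By Fact \ref{dprm}, $A$ is a projection of the solution set of a
finite system of conditions of the forms $i=1$, $i+j=p$ and $ij=p$. Replace
each integer unknown by an unknown which is required to commute with $a$, and
so is a power of $a$. Replace the three kinds of conditions by $x=a$, by
$xy=z$, and by a copy of $M(x,y,z)$ in new unknowns. Repeated use of Lemma
\ref{malcev} turns the resulting system into one equation. For the last
assertion take $A$ nonrecursive. \qed

\section{Arbitrary automorphisms}
In the proof of Proposition \ref{mult}, the twisted conjugacy classes of
finitely many elements $Xu$ told us enough about $X$. For a general
automorphism we have no traces or cocycles to work with, and we use geometry
in their place.

For the next three lemmas, $G$ is any torsion-free group acting
acylindrically on a geodesic $\delta$-hyperbolic space $S$. The first lemma
is a standard consequence of acylindricity, by an argument going back to
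\cite{BeF}.

\begin{Lemma}\label{overlap}
There is a constant $K$ with the following property. Let $h,h'\in G$ be
loxodromic, with axes $\alpha,\alpha'$ and with $\ell(h)=\ell(h')=L$. Suppose
that $p$ and $q$ each lie within $r$ of both axes, and $d(p,q)\geq K(r+L)$.
Then $h$ and $h'$ have the same pair of endpoints.
\end{Lemma}
{\em Proof.} Here $O(1)$ depends only on $\delta$. Remove a segment of length
$r+O(1)$ from each end of a geodesic $[p,q]$, and parametrize what remains as
$\eta:[0,T]\to S$. Quadrilaterals are thin, so $\eta$ lies within $O(1)$ of
both axes. After shifting the parameters of the axes, and inverting $h$ or
$h'$ if necessary, $\alpha(x)$ and $\alpha'(x)$ are within $O(1)$ of
$\eta(x)$ for all $x\in[0,T]$. So there is $c=O(1)$ such that $h^{-i}h'^{i}$
moves $\eta(x)$ by at most $c$ whenever $x$ and $x+iL$ lie in $[0,T]$.

Let $R,m$ be the acylindricity constants for $c$. As $L\geq\epsilon$, a large
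enough $K$ guarantees $T-mL\geq R$. The $m+1$ elements $h^{-i}h'^{i}$,
$0\leq i\leq m$, move both $\eta(0)$ and $\eta(T-mL)$ by at most $c$. So two
of them coincide, and $h^{j}=h'^{j}$ for some $j>0$. \qed

\vspace{5mm}
\noindent
The next lemma is the main step. It says that four conjugacy classes
determine a pair of elements up to conjugacy. Bogopolski and Ventura
\cite{BV} showed that a tuple in a torsion-free hyperbolic group is
determined up to conjugacy by the conjugacy classes of finitely many words,
where the words depend on the tuple. We need words which do not.

\begin{Lemma}\label{pair}
For every $C>0$ there is $N\geq 1$ such that the following holds. Let
$h,v\in G$ satisfy
\begin{equation}\label{good}
h\mbox{ is loxodromic},\qquad v\notin E(h),\qquad
\ell(v),\ \ell(hv)\leq C\ell(h).
\end{equation}
(i) If $h',\ v',\ h'v',\ h'^{N}v'$ are conjugate in $G$ to
$h,\ v,\ hv,\ h^{N}v$ respectively, then there is $z\in G$ with $h'=zhz^{-1}$
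and $v'=zvz^{-1}$.
\newline
(ii) The centralizer of $h^{N}v$ in $G$ is generated by $h^{N}v$.
\end{Lemma}
{\em Proof.} Put $w=h^{N}v$. In (i) we may conjugate the pair $(h',v')$ so
that $h'^{N}v'=w$. We show that $z$ can then be taken to be a power of $w$.

Let $L=\ell(h)=\ell(h')$. We write $O(L)$ for a quantity bounded in absolute
value by $L$ times a constant which depends on $C$ and the action, but not on
$N$ or on the elements. As $L\geq\epsilon$, constants are $O(L)$. Note that a
geodesic whose ends are within $O(L)$ of an axis stays within $O(L)$ of that
axis.

Let $\alpha,\alpha'$ be axes of $h,h'$. By Fact \ref{hyp}(iii) there is a
point $o$ which $h$ and $v$ move by $O(L)$, and a point $o'$ which $h'$ and
$v'$ move by $O(L)$. The last inequality of Fact \ref{hyp}(ii), with
$i=\lceil\kappa/\epsilon\rceil$, gives $d(o,\alpha)=O(L)$ and
$d(o',\alpha')=O(L)$. Also $d(wo,h^{N}o)=d(vo,o)=O(L)$, and similarly for
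$o'$. Therefore:

\vspace{2mm}
\noindent
(*) the points $o,wo$ are within $O(L)$ of $\alpha$, the points $o',wo'$ are
within $O(L)$ of $\alpha'$, and both $d(o,wo)$ and $d(o',wo')$ are $NL+O(L)$.

\vspace{2mm}
\noindent
We first estimate $\ell(w)$. Let $B=(w^{-1}o|wo)_{o}$, and let $q$ be the
point of $[o,wo]$ at distance $B$ from $o$. Then $q$ is at bounded distance
from $[o,w^{-1}o]$. So by (*), both $o$ and $q$ are within $O(L)$ of $\alpha$
and of $w^{-1}\alpha$. The latter is an axis of $w^{-1}hw=v^{-1}hv$, which
does not have the same pair of endpoints as $h$, because $v\notin E(h)$. By
Lemma \ref{overlap}, $B=O(L)$. If $N$ is large, Fact \ref{hyp}(i) applies to
the sequence $(w^{i}o)$, and we obtain
$$\ell(w)=NL+O(L)\geq\kappa.$$

Let $\omega$ be an axis of $w$. By (*), $w$ moves $o$ and $o'$ by
$\ell(w)+O(L)$. So by Fact \ref{hyp}(ii) they lie within $O(L)$ of points
$\omega(x)$ and $\omega(x')$ respectively. Conjugate $(h',v')$ by a power of
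$w$, and translate $o'$ and $\alpha'$ by the same power, so as to arrange
$|x-x'|\leq\ell(w)/2$. By (*), $\omega([x,x+\ell(w)])$ lies within $O(L)$ of
$\alpha$, and $\omega([x',x'+\ell(w)])$ lies within $O(L)$ of $\alpha'$. The
two intervals have a common subinterval of length
$\ell(w)/2=NL/2+O(L)$. So if $N$ is large, Lemma \ref{overlap} shows that $h$
and $h'$ have the same pair of endpoints. Any element conjugating $h$ to $h'$
then lies in the cyclic group $E(h)$. Hence $h'=h$, and $v'=h^{-N}w=v$. This
proves (i).

For (ii), let $z$ commute with $w$, and apply the above to
$(h',v')=(zhz^{-1},zvz^{-1})$. We find $i$ such that $z_{0}=w^{-i}z$ commutes
with both $h$ and $v$. In particular $z_{0}\in E(h)$. If $z_{0}\neq 1$ then
it is loxodromic with the same endpoints as $h$, and so
$v\in E(z_{0})=E(h)$, contrary to (\ref{good}). Thus $z=w^{i}$. \qed

\vspace{5mm}
\noindent
To arrange (\ref{good}) uniformly we use a ping-pong argument of the kind
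introduced by Abels, Margulis and Soifer \cite{AMS}. Fix $o\in S$ and write
$|g|=d(o,go)$.

\begin{Lemma}\label{ams}
Let $\Lambda$ be a non-elementary subgroup of $G$. There is a finite set
$U\subset\Lambda$ such that for every $g\in G$ some $u\in U$ satisfies
$\ell(gu)\geq|g|+1$.
\end{Lemma}
{\em Proof.} Take loxodromics $f_{1},f_{2},f_{3}\in\Lambda$, no two of which
share an endpoint. There is $B$ such that
$(f_{i}^{m}o|f_{j}^{m}o)_{o}\leq B-\delta$ for all $i\neq j$ and all
$m\in\Z$. Let $u_{i}=f_{i}^{m}$, with $m$ so large that each
$|u_{i}|>4B+2\kappa+1$. By hyperbolicity, for any point $p$ at most one $i$
has $(p|u_{i}o)_{o}>B$, and at most one $i$ has $(p|u_{i}^{-1}o)_{o}>B$.

Given $g$, choose $i$ with $(g^{-1}o|u_{i}o)_{o}\leq B$, and put
$g_{1}=gu_{i}$. Then $|g_{1}|\geq|g|+|u_{i}|-2B$. Next choose $j$ with
$(g_{1}^{-1}o|u_{j}o)_{o}\leq B$ and $(g_{1}o|u_{j}^{-1}o)_{o}\leq B$. Fact
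\ref{hyp}(i), applied to
$o,\ g_{1}o,\ g_{1}u_{j}o,\ g_{1}u_{j}g_{1}o,\ldots$, gives
$$\ell(g_{1}u_{j})\geq|g_{1}|+|u_{j}|-4B-2\kappa\geq|g|+1.$$
So the nine products $u_{i}u_{j}$ form a suitable set $U$. \qed

\vspace{5mm}
\noindent
From now on $H$ is a noncyclic torsion-free hyperbolic group, for example
$F_{n}$ with $n\geq 2$. It has trivial centre, so we identify it with the
group of inner automorphisms. Then $\theta x\theta^{-1}=\theta(x)$ for
$x\in H$ and $\theta\in\Aut(H)$. Fix an action of $\Aut(H)$ as in Fact
\ref{gh}. By Fact \ref{acyl}(iii), $H$ is non-elementary for this action.

\begin{Proposition}\label{iter}
Let $\phi\in\Aut(H)$ have infinite order in $\Out(H)$. Then there are
$t\in\phi H$ and $b\in H$ such that the elements $t^{k}(b)$, $k\in\Z$, are
distinct, and
$$\{(t^{k}(b),\,x,\,t^{k}(x)):k\in\Z,\ x\in H\}$$
is Diophantine in $(H,\phi)$.
\end{Proposition}
{\em Proof.} We work in $G=\langle H,\phi\rangle=H\rtimes\langle\phi\rangle$,
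which is torsion-free. Let $\chi:G\to\Z$ have kernel $H$ and send $\phi$ to
$1$. By Lemma \ref{ams} there is a loxodromic $t\in\phi H$. The map
$x\mapsto t(x)$ is given by a term of $(H,\phi)$ with parameters, and so each
fixed power of $t$ has Diophantine graph. As $E(t)$ is cyclic and
$\chi(t)=1$, we have $E(t)=\langle t\rangle$.

Take $g$ as in Fact \ref{acyl}(iv), and let $b=gt^{-\chi(g)}\in H$. Then
$J=\langle t,b\rangle$ is free on $t,b$. In particular the
$t^{k}(b)=t^{k}bt^{-k}$ are distinct. The elements
$$v_{j}=b^{j}tb^{-j}\qquad(j=1,2,3,4)$$
freely generate a free group, and $E(v_{j})=\langle v_{j}\rangle$. By Fact
\ref{acyl}(iii), $J$ and $J\cap H$ are non-elementary. Let $U\subset J\cap H$
be given by Lemma \ref{ams}. Choose $C$ such that
$$C\geq 1+|u|+|v_{j}|\quad\mbox{for all }u\in U\mbox{ and all }j,$$
and such that the pair $(t,bt)$ satisfies (\ref{good}). Let $N$ be given by
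Lemma \ref{pair}. Write $(h,v)\approx(h',v')$ if $h,v,hv,h^{N}v$ are
conjugate in $G$ to $h',v',h'v',h'^{N}v'$ respectively.

\vspace{2mm}
\noindent
{\em Claim 1.} The relation $(y_{1}t,y_{2}t)\approx(y_{3}t,y_{4}t)$ on
$H^{4}$ is Diophantine.
\newline
{\em Proof.} Each of the four conditions says that $At^{m}$ is conjugate to
$Bt^{m}$, where $m\in\{1,2,N+1\}$ and $A,B\in H$ are given by terms in the
$y_{i}$. If $At^{m}z=zBt^{m}$, the same holds with $z$ replaced by
$(At^{m})^{l}z$ for any $l\in\Z$. So we may suppose that $z=Zt^{i}$ with
$Z\in H$ and $0\leq i<m$. The condition is therefore equivalent to
$$\exists Z\ \bigvee_{0\leq i<m}A\cdot t^{m}(Z)=Z\cdot t^{i}(B).$$
This proves Claim 1. (When $m=1$ and $B=t^{k}(A)$, the orbit product
$P_{k}(A,t)$ is a witness, as in section 2.)

\vspace{2mm}
\noindent
{\em Claim 2.} If $x,x'\in H$ and $(xtu,v_{j})\approx(x'tu,v_{j})$ for all
$u\in U$ and all $j$, then $x=x'$.
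\newline
{\em Proof.} Choose $u\in U$ such that $h=xtu$ has $\ell(h)\geq|xt|+1$, and
put $h'=x'tu$. Both $\ell(v_{j})$ and $\ell(hv_{j})$ are at most
$|xt|+|u|+|v_{j}|\leq C\ell(h)$. The cyclic group $E(h)$ contains at most one
of the $v_{j}$. So $(h,v_{j})$ satisfies (\ref{good}) for three values of
$j$, say $j=1,2,3$. For these, Lemma \ref{pair}(i) gives $z_{j}$ which
commutes with $v_{j}$ and satisfies $z_{j}hz_{j}^{-1}=h'$. Thus $z_{j}$ is a
power of $v_{j}$.

The elements $z_{1}^{-1}z_{2}$ and $z_{1}^{-1}z_{3}$ centralize $h$, so lie
in $E(h)$ and commute with each other. If $h\neq h'$ then no $z_{j}$ is
trivial, and this contradicts the freeness of
$\langle v_{1},v_{2},v_{3}\rangle$. So $h=h'$, which proves Claim 2.

\vspace{2mm}
\noindent
For $c\in H$, let $w\mapsto w[c]$ be the homomorphism $J\to G$ which fixes
$t$ and sends $b$ to $c$. For fixed $w$, the element $w[c]\,t^{-\chi(w)}$ is
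a fixed product of elements $t^{i}(c)^{\pm 1}$. Let $R(c,x,y)$ be the
conjunction of
$$(t,bt)\approx(t,ct)\qquad\mbox{and}\qquad
(xtu,v_{j})\approx(yt\,u[c],v_{j}[c])\quad(u\in U,\ 1\leq j\leq 4).$$
All the entries of these pairs lie in $Ht$, so $R$ is Diophantine by Claim 1.

If $c=t^{k}(b)$ then $w[c]=t^{k}wt^{-k}$ for all $w\in J$. If also
$y=t^{k}(x)$, then conjugation by $t^{k}$ shows that $R(c,x,y)$ holds.

Conversely, assume $R(c,x,y)$. By the first conjunct and Lemma
\ref{pair}(i), some $z$ commutes with $t$ and conjugates $bt$ to $ct$. Then
$z=t^{k}$ for some $k$, and $c=t^{k}(b)$. Conjugate the right-hand pairs of
the other conjuncts by $t^{-k}$. This gives the hypothesis of Claim 2 with
$x'=t^{-k}(y)$. So $y=t^{k}(x)$. \qed

\vspace{5mm}
\noindent
We call $t^{k}(b)$ the {\em $t$-code} of $k$. By Proposition \ref{iter} the
set of $t$-codes is Diophantine. So is addition of codes, because
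$t^{k+l}(b)=t^{k}(t^{l}(b))$.

\begin{Theorem}\label{two}
Let $H$ be a noncyclic torsion-free hyperbolic group. Suppose that the images
of $\phi,\psi\in\Aut(H)$ generate a subgroup of $\Out(H)$ isomorphic to
$\Z^{2}$. Then there is a copy of the ring $\Z$ in $H$ whose underlying set,
addition and multiplication are Diophantine in $(H,\phi,\psi)$. Consequently,
solvability of finite systems of equations over $H$ twisted by $\phi$ and
$\psi$ is undecidable. If $H$ is free, this holds already for single
equations.
\end{Theorem}
{\em Proof.} Let $G=\langle H,\phi,\psi\rangle$, and let $\pi:G\to\Z^{2}$ be
the homomorphism with kernel $H$ which sends $\phi,\psi$ to $(1,0),(0,1)$.
The group $G$ is torsion-free. Proposition \ref{iter} gives $s\in\phi H$ and
$t\in\psi H$, each with its own codes. Let $U\subset H$ be given by Lemma
\ref{ams}, applied in $G$. For integers $k,q,p$ consider the condition

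\vspace{2mm}
\noindent
(**) for each $u\in U$ there is $y\in H$ such that $ys^{p}t^{q}$ commutes
with $s^{k}tu$.

\vspace{2mm}
\noindent
We claim that (**) holds if and only if $p=kq$. If $p=kq$ then
$\pi((s^{k}tu)^{q})=(p,q)$, so $(s^{k}tu)^{q}$ has the form $ys^{p}t^{q}$.
Conversely, choose $u\in U$ such that $h=s^{k}tu$ is loxodromic. Then
$\pi(E(h))$ is a cyclic subgroup of $\Z^{2}$ containing the primitive vector
$(k,1)$, so it is generated by $(k,1)$. By (**) it contains $(p,q)$, whence
$p=kq$.

Next, (**) is a Diophantine condition on the $s$-codes of $k,p$ and the
$t$-code of $q$. Indeed, $U$ is finite, and two automorphisms commute exactly
when their two composites agree on a fixed finite generating set of $H$. The
value of either composite at a generator is computed in six steps. Each step
is conjugation by $y$ or $u$, or an application of $t$, $s^{k}$, $s^{p}$ or
$t^{q}$. We introduce an unknown for the result of each step, and use
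Proposition \ref{iter} for the steps of the last three kinds.

Putting $k=1$, we see that the relation between the $s$-code and the $t$-code
of the same integer is Diophantine. Hence multiplication of $s$-codes is
Diophantine. The remaining assertions follow from Fact \ref{dprm} and Lemma
\ref{malcev}. \qed

\vspace{5mm}
\noindent
For example, Theorem \ref{two} applies to the fundamental group of a closed
orientable surface of genus at least $2$, with the Dehn twists about two
disjoint, nonisotopic essential curves. With only one automorphism we get
divisibility in place of multiplication, and this is enough for the first
order theory.

\begin{Theorem}\label{one}
Let $H$ be a noncyclic torsion-free hyperbolic group, and let
$\phi\in\Aut(H)$ have infinite order in $\Out(H)$. Then $(H,\cdot,\phi)$
interprets the ring $\Z$, with parameters. In particular its theory is
unstable and undecidable.
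\end{Theorem}
{\em Proof.} Let $G,\chi,t$ be as in the proof of Proposition \ref{iter}. We
claim that $k$ divides $p$ if and only if
$$\mbox{for every }x\in H\mbox{ there is }y\in H\mbox{ such that }yt^{p}
\mbox{ commutes with }xt^{k}.$$
If $k$ divides $p$, take for $yt^{p}$ a power of $xt^{k}$. For the converse,
fix a loxodromic $h\in H$. As $E(h)$ is cyclic and $\chi(h)=0$, we have
$E(h)\subseteq H$. If $k=0$, the choice $x=h$ therefore gives $p=0$. If
$k\neq 0$ then $t^{k}\notin E(h)$, so the pair $(h,t^{k})$ satisfies
(\ref{good}) for some $C$. By Lemma \ref{pair}(ii) there is $N$ such that
$h^{N}t^{k}$ generates its own centralizer. The choice $x=h^{N}$ then gives
$p\in k\Z$.

As in the proof of Theorem \ref{two}, the displayed condition is first order
in the $t$-codes of $k$ and $p$. So $(\Z,+,1,\mid)$ is interpretable. It is
classical that this structure defines multiplication \cite{Robinson}, and we
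recall why. The conditions ``$m$ is a least common multiple of $k$ and
$k+1$'' and ``$k-1$ divides $m-2$'' determine $m=k(k+1)$, except when $k-1$
divides $4$. These finitely many cases can be listed. Finally,
$2kl=(k+l)(k+l+1)-k(k+1)-l(l+1)$. \qed

\begin{Corollary}\label{stable}
Let $n\geq 2$. If the expansion of $F_{n}$ by a set of automorphisms is
stable, then these automorphisms generate a finite subgroup of $\Out(F_{n})$.
\end{Corollary}
{\em Proof.} The group $\Out(F_{n})$ is virtually torsion-free, so each of
its infinite subgroups has an element of infinite order. Any product of the
given automorphisms and their inverses is definable in the expansion. Now
apply Theorem \ref{one}. \qed

\section{Questions and problems}
Theorem (B) covers the finite subgroups of $\Out(F_{n})$, and Theorem
\ref{two} covers those which contain $\Z^{2}$. The first two problems concern
the subgroups in between.

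\begin{Problem} Let $\phi$ have infinite order in $\Out(F_{n})$. Are
equations twisted by $\phi$ alone decidable?
\end{Problem}

\noindent
{\em Comment.} Represent $xt^{k}$ by the pair $(x,t^{k}(b))$. Proposition
\ref{iter} then shows that the problem is equivalent to solving ordinary
systems in $F_{n}\rtimes_{\phi}\Z$, with some unknowns required to lie in
$F_{n}$. So it is close to the case of first Betti number $1$ left open in
\cite{CG}. Theorem \ref{one} does not answer it, since the definition of
multiplication there uses universal quantifiers.

\begin{Problem} Are twisted equations decidable in $F_{2}$?
\end{Problem}

\noindent
{\em Comment.} The group $\Out(F_{2})=GL_{2}(\Z)$ is virtually free, so
Theorem \ref{two} never applies. Theorem \ref{one} does apply, so a positive
answer could not extend to the full first order theory.

\begin{Problem} Does the converse of Corollary \ref{stable} hold?
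\end{Problem}

\noindent
{\em Comment.} For inner automorphisms this is Sela's theorem \cite{Sela}. A
positive answer would mean that the hypothesis of Theorem (B) characterizes
the stable expansions of $F_{n}$ by automorphisms.

\begin{thebibliography}{99}

\bibitem{AD} C. Abbott and F. Dahmani, Property $P_{naive}$ for
acylindrically hyperbolic groups, Math. Z. 291 (2019), 555--568.

\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, Semigroups containing
proximal linear maps, Israel J. Math. 91 (1995), 1--30.

\bibitem{BeF} M. Bestvina and K. Fujiwara, Bounded cohomology of subgroups of
mapping class groups, Geom. Topol. 6 (2002), 69--89.

\bibitem{BMMV} O. Bogopolski, A. Martino, O. Maslakova and E. Ventura, The
conjugacy problem is solvable in free-by-cyclic groups, Bull. London Math.
Soc. 38 (2006), 787--794.

\bibitem{BV} O. Bogopolski and E. Ventura, On endomorphisms of torsion-free
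hyperbolic groups, Internat. J. Algebra Comput. 21 (2011), 1415--1446.

\bibitem{Bowditch} B. Bowditch, Tight geodesics in the curve complex, Invent.
Math. 171 (2008), 281--300.

\bibitem{BrF} E. Breuillard and K. Fujiwara, On the joint spectral radius for
isometries of non-positively curved spaces and uniform growth, Ann. Inst.
Fourier 71 (2021), 317--391.

\bibitem{BS} J. R. B\"uchi and S. Senger, Definability in the existential
theory of concatenation and undecidable extensions of this theory, Z. Math.
Logik Grundlag. Math. 34 (1988), 337--342.

\bibitem{Carvalho} A. Carvalho, The Post Correspondence Problem for free
groups is undecidable, arXiv:2607.13951.

\bibitem{CG} L. Ciobanu and A. Garreta, Group equations with abelian
predicates, arXiv:2204.13946.

\bibitem{CGL} L. Ciobanu, R. D. Gray and A. Levine, The Diophantine Problem
with constraints in some free-by-cyclic groups, arXiv:2610.29831.

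\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, {\em
G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441,
Springer, 1990.

\bibitem{Coulon} R. Coulon, On the geometry of Burnside quotients of torsion
free hyperbolic groups, Internat. J. Algebra Comput. 24 (2014), 251--345.

\bibitem{DG} F. Dahmani and V. Guirardel, Foliations for solving equations in
groups: free, virtually free, and hyperbolic groups, J. Topol. 3 (2010),
343--404.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded
subgroups and rotating families in groups acting on hyperbolic spaces, Mem.
Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem{DE} V. Diekert and M. Elder, Solutions to twisted word equations and
equations in virtually free groups, Internat. J. Algebra Comput. 30 (2020),
731--819.

\bibitem{DFNT} V. Diekert, A. E. Frid, S. Natterer and A. Thumm, Twisted
equations and palindrome length, arXiv:2610.14536.

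\bibitem{Durnev} V. G. Durnev, Equations with endomorphisms in free
semigroups, Diskr. Mat. 4:2 (1992), 136--141.

\bibitem{GH} A. Genevois and C. Horbez, Acylindrical hyperbolicity of
automorphism groups of infinitely ended groups, J. Topol. 14 (2021),
963--991.

\bibitem{GL} R. D. Gray and A. Levine, Undecidable Diophantine problems in
generalisations of one-relator groups, arXiv:2605.30535.

\bibitem{Kourovka} E. I. Khukhro and V. D. Mazurov (eds.), {\em Unsolved
problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{Lyndon} R. C. Lyndon, The equation $a^{2}b^{2}=c^{2}$ in free
groups, Michigan Math. J. 6 (1959), 89--95.

\bibitem{Makanin} G. S. Makanin, Equations in a free group, Math. USSR-Izv.
21 (1983), 483--546.

\bibitem{Mat} Yu. V. Matiyasevich, {\em Hilbert's Tenth Problem}, MIT Press,
1993.

\bibitem{Osin} D. Osin, Acylindrically hyperbolic groups, Trans. Amer. Math.
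Soc. 368 (2016), 851--888.

\bibitem{Pillay} A. Pillay, Forking in the free group, J. Inst. Math. Jussieu
7 (2008), 375--389.

\bibitem{Robinson} J. Robinson, Definability and decision problems in
arithmetic, J. Symbolic Logic 14 (1949), 98--114.

\bibitem{Sela} Z. Sela, Diophantine geometry over groups VIII: Stability,
Ann. of Math. 177 (2013), 787--868.

\end{thebibliography}
\end{document}
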